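\documentclass[11pt]{article}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand\Mod{{\rm Mod}}
\newcommand\Sym{{\rm Sym}}
\newcommand\ent{{\rm ent}}
\newcommand\Aut{{\rm Aut}}
\newcommand\Out{{\rm Out}}
\newcommand\Z{\mathbb{Z}}

\title{Generating Mapping Class Groups with Slow Growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Mod_g$ be the mapping class group of a closed oriented surface of
genus $g$. Its entropy is the infimum, over all finite generating sets,
of the logarithm of the exponential growth rate. The entropy is known to
be positive in each genus, and Farb asked how it behaves as $g$ tends to
infinity. We prove that it has no positive lower bound independent of
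the genus: for every $\varepsilon>0$ there is an $N$ such that $\Mod_g$
has entropy less than $\varepsilon$ for all large $g\equiv 1 \pmod N$.
It follows that there is a finitely generated acylindrically hyperbolic
group of non-uniform exponential growth. We also show that the entropies
of $\Aut(F_n)$, $\Out(F_n)$, ${\rm GL}_n(\Z)$ and ${\rm Sp}_{2n}(\Z)$
tend to zero. We do not decide whether the entropy of $\Mod_g$ tends to
zero along all genera.
\end{abstract}

\section{Introduction}

Let $\Mod_g$ denote the group of isotopy classes of
orientation-preserving homeomorphisms of a closed oriented surface of
genus $g$. For a group $\Lambda$ with a finite generating set $A$, let
$B_A(R)$ be the set of products of at most $R$ elements of
$A\cup A^{-1}$. The function $|B_A(R)|$ is submultiplicative, so
\begin{equation}
\label{fekete}
\ent(\Lambda,A)=\lim_{R\to\infty}\frac{\log|B_A(R)|}{R}
=\inf_{R\geq 1}\frac{\log|B_A(R)|}{R}.
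\end{equation}
The \emph{entropy} $\ent(\Lambda)$ is the infimum of $\ent(\Lambda,A)$
over all $A$. It does not increase when we pass to a quotient. A group
has \emph{uniform exponential growth} if its entropy is positive.

Gromov asked whether exponential growth is always uniform, and Wilson
(see~\cite{Wi}) found the first counterexample. The answer is positive
for hyperbolic groups by Koubi~\cite{Kou}, for relatively hyperbolic
groups by Xie~\cite{Xi}, and for linear groups in characteristic zero by
Eskin, Mozes and Oh~\cite{EMO}. It is natural to ask the same question
for finitely generated acylindrically hyperbolic groups. This was left
open by Minasyan and Osin in~\cite{MO}.

Anderson, Aramayona and Shackleton (see~\cite{AAS}) observed that
$\ent(\Mod_g)>0$, and Mangahas~\cite{Ma} extended this to finitely
generated subgroups which are not virtually abelian. These lower bounds
depend on the genus. Upper bounds come from small generating sets.
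Brendle and Farb~\cite{BF} generated $\Mod_g$ by $6$ involutions for
$g\geq 3$, Kassabov~\cite{Ka} by $4$ for $g\geq 7$, and
Korkmaz~\cite{Kor} by $3$ for $g\geq 8$. The last result gives
$\ent(\Mod_g)\leq\log 2$, and all earlier upper bounds known to us are
constants. In~\cite[\S 3]{Fa} Farb asked for explicit bounds on
$\ent(\Mod_g)$ and for its behaviour as $g\to\infty$.

Our main result shows that the entropy is not bounded away from zero.
Let $\eta$ be the real root of $t^3+t^2+t-2$ and put
$\theta=\log 2/\log(2/\eta)=0.767\ldots$

\begin{theorem}
\label{main}
There is a constant $C$ such that for every $n\geq 2$ the following
groups have entropy at most $Cn^{\theta-1}(\log n)^2$:

a) $\Mod_g$, whenever $g>(n!)^6$ and $n!$ divides $g-1$;

b) $\Aut(F_n)$, $\Out(F_n)$, ${\rm GL}_n(\Z)$ and ${\rm Sp}_{2n}(\Z)$.

\noindent
In particular $\liminf_{g\to\infty}\ent(\Mod_g)=0$.
\end{theorem}

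\begin{corollary}
\label{acyl}
There is a finitely generated acylindrically hyperbolic group which has
exponential growth but not uniform exponential growth. It can be chosen
to have Kazhdan's property (T) and to be a quotient of $\Mod_g$ for
every $g\geq 3$.
\end{corollary}

\begin{remark}
Taking $g=(n!)^6+1$ gives $\ent(\Mod_g)\leq C'(\log g)^{-0.23}$ for
infinitely many $g$. Thus we determine the lower limit in Farb's
problem, but not the full asymptotic behaviour.
\end{remark}

\begin{remark}
The proof is built on the method of Kassabov~\cite{Ka}, which refines
that of~\cite{BF}. There the product of two involutions is a rotation
which carries three twists over the whole surface. A single generator is
given several tasks on disjoint subsurfaces, and the lantern relation
recovers a twist from differences of twists. This keeps the number of
generators independent of the genus. We use the same devices to pack an
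unbounded number of subsurface groups into a bounded number of elements.
A rotation and a twist produce many distinct short words, so these
elements are moved around by a different group generated by involutions,
namely the Grigorchuk group with some transpositions added.
\end{remark}

\begin{remark}
Groups with entropy tending to zero were obtained from the Grigorchuk
group by Grigorchuk and de la Harpe~\cite{GH}. The use of inverted
orbits, and the idea of placing generators at distant points of an
orbit, are due to Bartholdi and Erschler~\cite{BE1,BE2}. These
constructions give groups which are close to direct products. We avoid
this by adding transpositions far from the other generators. We also
recall an announcement of Sauer and Schesler on the non-uniform growth
of Thompson's group $V$. We have not been able to verify this
recollection, and we claim no priority for part b) or for the first
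sentence of Corollary~\ref{acyl} should they be covered by that work.
\end{remark}

\section{Generating a group by a symmetric group and local elements}

Let $\Omega$ be a set with $n$ elements, and suppose that
$G=\Sym(\Omega)$ is a subgroup of a group $\Lambda$. For
$\tau\subset\Omega$ we write $G_\tau$ for the pointwise stabilizer of
$\tau$. We say that $y_1,\dots,y_q\in\Lambda$ are \emph{local on $\tau$}
if
\begin{itemize}
\item[(L1)] every $y_j$ commutes with $G_\tau$;
\item[(L2)] $y_i$ commutes with $\sigma y_j\sigma^{-1}$ for all $i,j$
and all $\sigma\in G$ such that $\sigma\tau\cap\tau=\emptyset$.
\end{itemize}
No relation is required among $y_1,\dots,y_q$ themselves. The goal of
this section is the following statement.

\begin{theorem}
\label{local}
For all $q,r\geq 1$ there is a constant $C(q,r)$ with the following
property. If $n\geq 2$ and $\Lambda$ is generated by $G$ and $q$
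elements which are local on a set of size $r$, then
$$
\ent(\Lambda)\leq C(q,r)\,n^{\theta-1}(\log n)^2 .
$$
\end{theorem}

Let $X_k$ be the set of words of length $k$ in the letters $0$ and $1$.
The Grigorchuk group $\Gamma$ is generated by four involutions
$a,b,c,d$, which act on all the sets $X_k$. The involution $a$ changes
the first letter of a word, and
$$
\begin{array}{lll}
b(0w)=0\,a(w), & c(0w)=0\,a(w), & d(0w)=0w,\\
b(1w)=1\,c(w), & c(1w)=1\,d(w), & d(1w)=1\,b(w).
\end{array}
$$
Put $\mathcal N=\{1,a,b,c,d\}$. We need four known facts, in which $C_0$
is a constant and $R\geq 1$.
\begin{itemize}
\item[(G1)] $\Gamma$ is transitive on each $X_k$.
\item[(G2)] If $u\in\Gamma$ has length at most $2^J$ and $v\in X_J$,
then there is $f\in\mathcal N$ such that $u(vw)=u(v)f(w)$ for all $w$.
\item[(G3)] At most $\exp(C_0R^\theta)$ elements of $\Gamma$ have length
at most $R$.
\item[(G4)] If $s_1,\dots,s_\ell\in\{a,b,c,d\}$ and $\ell\leq R$, then
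for each $k$ the set $\{s_1\cdots s_i(1^k):0\leq i\leq\ell\}$ has at
most $C_0R^\theta$ elements.
\end{itemize}
The first two are in~\cite{Gr}; (G2) follows by iterating the fact that
an element of length $\ell$ has sections of length at most $(\ell+1)/2$.
The bound (G3) is due to Bartholdi~\cite{Ba}. The bound (G4) is the
estimate of Bartholdi and Erschler~\cite[\S 4]{BE1} for the inverted
orbit of the ray $1^\infty$, truncated to the first $k$ letters.

\begin{proof}[Proof of Theorem~\ref{local}]
The group $\Lambda$ is generated by $q+2$ elements, so we may assume
that $n$ is large in terms of $q$ and $r$.

We first choose a generating set. Fix the least $l$ with $2^l>25q$.
There are words $w_0,\dots,w_q\in X_l$ for which the sets
$\mathcal Nw_j$ are pairwise disjoint, since each word already chosen
excludes at most $25$ words. Let $J$ be the largest integer with
$r2^{J+l}\leq n-1$, and put
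$$
R=2^J,\qquad X=X_{J+l},\qquad x_j=1^Jw_j\in X .
$$
Write $n-1-r|X|$ as a sum of distinct powers $2^k$, where $k$ runs over
a set $I$ of size at most $\log_2 n$. Then we can identify
$$
\Omega=\{o\}\ \sqcup\ \big(X\times\{1,\dots,r\}\big)\ \sqcup\
\bigsqcup_{k\in I}X_k .
$$
Let $\Gamma$ act on $\Omega$ by fixing $o$, acting on the first
coordinate of $X\times\{1,\dots,r\}$, and acting on each $X_k$. We use
the same letter for an element of $\Gamma$ and for its image in $G$.

Let $Z$ consist of the points $(x_0,i)$ for $1\leq i\leq r$ and the
points $1^k\in X_k$ for $k\in I$. By (G1), every point other than $o$
lies in the orbit of a point of $Z$. Hence $a,b,c,d$ and the
transpositions $t_z=(o\ z)$, $z\in Z$, generate $G$.

Let $y_1,\dots,y_q$ be the given elements, local on $\tau$. For $x\in X$
put $\tau_x=\{x\}\times\{1,\dots,r\}$. Choose $\sigma_j\in G$ with
$\sigma_j\tau=\tau_{x_j}$, and let $y_j'=\sigma_jy_j\sigma_j^{-1}$. Our
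generating set of $\Lambda$ is
$$
A=\{a,b,c,d\}\cup\{t_z:z\in Z\}\cup\{y_1',\dots,y_q'\}.
$$
An element of $\Gamma$ which fixes $x_j$ fixes $\tau_{x_j}$ pointwise.
By (L1), the conjugate $uy_j'u^{-1}$ with $u\in\Gamma$ therefore depends
only on $j$ and on the point $x=u(x_j)$. Denote it by $y_{j,x}$. It has
the form $\sigma y_j\sigma^{-1}$ with $\sigma\tau=\tau_x$. So (L1) and
(L2) give
\begin{equation}
\label{commute}
[y_{j,x},G_{\tau_x}]=1,\qquad
[y_{j,x},y_{j',x'}]=1\ \mbox{ for } x\neq x'.
\end{equation}

Now consider a word of length at most $R$ in $A\cup A^{-1}$. Let
$s_1,\dots,s_\ell$ be those of its letters which are among $a,b,c,d$, in
order, and put $u_i=s_1\cdots s_i$, with $u_0=1$. Moving these letters
to the right, we write the word as a product of conjugates
$u_it_zu_i^{-1}$ and $u_i(y_j')^{\pm1}u_i^{-1}$, followed by $u_\ell$.

For $0\leq j\leq q$ let $O_j=\{u_i(x_j):0\leq i\leq\ell\}$. By (G2),
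every point of $O_j$ is a word $u_i(1^J)$ followed by a word in
$\mathcal Nw_j$. Hence the sets $O_0,\dots,O_q$ are pairwise disjoint,
and by (G4) each has at most $m=\lceil 5C_0R^\theta\rceil$ elements.
The transpositions $u_it_zu_i^{-1}$ are supported in the set
$$
E=\{o\}\cup\big(O_0\times\{1,\dots,r\}\big)\cup
\{u_i(1^k):k\in I,\ 0\leq i\leq\ell\},
$$
which has at most $e=1+(r+|I|)m$ elements. The other conjugates are of
the form $y_{j,x}^{\pm1}$ with $j\geq 1$ and $x\in O_j$. For such $x$
the set $\tau_x$ is disjoint from $E$, and $x$ determines $j$. By
(\ref{commute}) these conjugates commute with each other and with
$\Sym(E)$. Thus our word is equal to
$$
\pi\cdot\prod_{j=1}^q\prod_{x\in O_j}y_{j,x}^{\,k_{j,x}}\cdot u_\ell,
\qquad \pi\in\Sym(E),\quad |k_{j,x}|\leq R .
$$

It remains to count such expressions, as the word varies. The
permutation $\pi$ is determined by a list of $e$ points and their
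images. The middle product is determined by a list of $qm$ triples
$(j,x,k_{j,x})$. The number of possibilities for $u_\ell$ is bounded by
(G3). Therefore
$$
\log|B_A(R)|\leq 2e\log n+qm\log\big(qn(2R+1)\big)+C_0R^\theta
\leq C_1R^\theta(\log n)^2,
$$
where $C_1$ depends only on $q$ and $r$. Since $R>(n-1)/(r2^{l+1})$, the
theorem follows from (\ref{fekete}).
\end{proof}

This already gives part b) of Theorem~\ref{main}. By Nielsen's theorem,
$\Aut(F_n)$ is generated by the permutations of a basis
$\xi_1,\dots,\xi_n$ and by the two automorphisms
$\xi_1\mapsto\xi_1^{-1}$ and $\xi_1\mapsto\xi_1\xi_2$, which fix the
other basis elements. These two are local on $\{1,2\}$. The groups
$\Out(F_n)$ and ${\rm GL}_n(\Z)$ are quotients of $\Aut(F_n)$. The group
${\rm Sp}_{2n}(\Z)$ is generated by the permutations of the pairs
$(e_i,f_i)$ of a symplectic basis and by the transvections along $e_1$,
$f_1$ and $e_1-e_2$, which are again local on $\{1,2\}$.

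\section{Generating the mapping class group by local elements}

A periodic mapping class cannot be supported on a small subsurface, so
no symmetric group permutes the handles as it permutes a basis of $F_n$.
Instead we will let $G$ act freely on the surface. A local element will
then act simultaneously on very many disjoint subsurfaces, and we will
have to separate them afterwards. Below, a quantity is called
\emph{bounded} if it has an upper bound independent of $n$ and $g$.

\begin{theorem}
\label{modlocal}
There are constants $q$, $r$ and $n_0$ with the following property. If
$n\geq n_0$, $g>(n!)^6$ and $n!$ divides $g-1$, then $\Mod_g$ is
generated by a subgroup $G\cong\Sym_n$ and by $q$ elements which are
local on a set of size $r$.
\end{theorem}

For a compact connected oriented surface $W$, the group $\Mod(W)$
consists of the mapping classes which fix the boundary pointwise. If $W$
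lies in a larger surface, we extend mapping classes by the identity
without changing notation. We write $T_c$ for the Dehn twist about a
curve $c$.

We will use the following standard generating set
(see~\cite[\S 2]{LP} and~\cite[\S 4.4]{FM}). Let $W$ have genus
$h\geq 2$ and $p\geq 1$ boundary components. Then $W$ is a regular
neighbourhood of a union of curves
\begin{equation}
\label{tree}
e_1,\dots,e_p,\quad c_1,\dots,c_{2h-1},
\end{equation}
where $c_i$ meets $c_{i+1}$ once, each $e_i$ meets $c_1$ once, and all
other pairs are disjoint. The group $\Mod(W)$ is generated by the twists
about these curves and about one more curve $z$, which meets $c_3$ once
and lies in a regular neighbourhood of $e_1\cup c_1\cup c_2$. All these
curves are non-separating. Hence $\Mod(W)$ is the normal closure of any
one twist about a non-separating curve.

\subsection{The lantern relation and direct products}

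If $W$ has genus at least $3$, it contains a lantern whose four boundary
curves $a_i$ and three interior curves $x_i$ are all non-separating. As
in~\cite{Ka}, we write the lantern relation in the form
\begin{equation}
\label{lantern}
T_{a_4}=(T_{x_1}T_{a_1}^{-1})(T_{x_2}T_{a_2}^{-1})(T_{x_3}T_{a_3}^{-1}).
\end{equation}
It has the following well-known consequence.

\begin{lemma}
\label{perfect}
Let $W$ have genus at least $3$ and non-empty boundary, and let $\alpha$
and $\beta$ be curves which meet once. Then $\Mod(W)$ is the normal
closure of $[T_\alpha,T_\beta]$. In particular it is perfect.
\end{lemma}
\begin{proof}
In the quotient by this normal closure, $T_\alpha$ and $T_\beta$ commute
and satisfy the braid relation, so they are equal. By conjugation the
same is true for any two curves which meet once. Hence all the
generators listed above have the same image $t$. The quotient is
therefore cyclic, and every twist about a non-separating curve maps to
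$t$. Now (\ref{lantern}) gives $t=1$.
\end{proof}

Let $Y$ be a surface of genus $h\geq 3$ with one boundary component. As
in~\cite[\S 2]{Ka}, it carries curves $\alpha_i,\beta_i$ for
$1\leq i\leq h$ and $\gamma_i$ for $1\leq i<h$, whose twists generate
$\Mod(Y)$ by~\cite{Jo}. The curve $\alpha_i$ meets $\beta_i$ once and is
disjoint from the other $\beta_j$. There is also a rotation
$\varrho\in\Mod(Y)$ which takes each of these curves to the next one in
its family. To obtain it, place the handles symmetrically around the
centre of a disk, turn the disk by $2\pi/h$, and undo the turn in a
collar of the boundary. So $\Mod(Y)$ is generated by $\varrho$,
$T_{\alpha_1}$, $T_{\beta_1}$ and $T_{\gamma_1}$. With one more
generator we can treat many surfaces at once.

\begin{lemma}
\label{product}
Let $Y_1,\dots,Y_N$ be surfaces with one boundary component and genus at
least $\max(N,3)$. Then $\Mod(Y_1)\times\dots\times\Mod(Y_N)$ is
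generated by $5$ elements.
\end{lemma}
\begin{proof}
Let $\bar\varrho$, $\bar T_\alpha$, $\bar T_\beta$, $\bar T_\gamma$ be
the elements which are equal to $\varrho$, $T_{\alpha_1}$,
$T_{\beta_1}$, $T_{\gamma_1}$, respectively, in every factor. Let $D$ be
the element which is equal to $T_{\beta_i}$ in the $i$-th factor, for
each $i$. The group $P$ generated by these five elements maps onto every
factor, so its intersection with each factor is normal in that factor.
The commutator
$$
[\,\bar\varrho^{\,j-1}\,\bar T_\alpha\,\bar\varrho^{\,1-j},\ D\,]
$$
has $i$-th coordinate $[T_{\alpha_j},T_{\beta_i}]$, which is trivial for
$i\neq j$. By Lemma~\ref{perfect}, $P$ contains the $j$-th factor.
\end{proof}

\subsection{Subsurfaces and bands}

The next two lemmas are read off from the configuration (\ref{tree}).
The second is the usual stabilization lemma; compare~\cite{CS}.

\begin{lemma}
\label{oneboundary}
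Let $W$ have genus $h\geq 2$ and $p\geq 1$ boundary components. There
are subsurfaces $Y_1,\dots,Y_p$, each of genus $h$ with one boundary
component, such that the groups $\Mod(Y_i)$ generate $\Mod(W)$.
\end{lemma}
\begin{proof}
Take for $Y_i$ a regular neighbourhood of the chain
$e_i,c_1,\dots,c_{2h-1}$. The curve $z$ lies in $Y_1$.
\end{proof}

\begin{lemma}
\label{band}
Let $W$ have genus at least $2$, and let $W'$ be an oriented surface
obtained from $W$ by attaching a band. Let $c$ be a non-separating curve
in $W'$ which runs once along the band. Then $\Mod(W')$ is generated by
$\Mod(W)$ and $T_c$.
\end{lemma}
\begin{proof}
The arc $c\cap W$ either joins two different boundary components of $W$,
or has both ends on one component and is non-separating. In each case
the arc is unique up to an orientation-preserving homeomorphism of $W$,
and such a homeomorphism extends over the band. So it suffices to check
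one example of each kind.

Write $W'$ as a neighbourhood of the curves (\ref{tree}). In the first
case take $c=c_{2h-1}$. In the second case $p\geq 2$, and we take
$c=e_p$. In both cases $W$ is a neighbourhood of the remaining curves,
and it contains $z$.
\end{proof}

\subsection{A surface with a free action of the symmetric group}

From now on $G=\Sym(\Omega)$, where $n=|\Omega|$ is large. We first
construct a graph of bounded degree on which $G$ acts freely, and whose
cycles can all be built from short ones.

Let $\Theta_0$ be the Cayley graph of $G$ with respect to two
non-trivial generators. It has one edge from $\sigma$ to $\sigma s$ for
each $\sigma\in G$ and each generator $s$; multiple edges are allowed.
Fix a spanning tree $\mathcal T$ of $\Theta_0$. The graph $\Theta$ has
vertices $(v,h)$, where $v\in G$ and the \emph{level} $h$ satisfies
$1\leq h\leq|G|^2$. Its edges are of three kinds.
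\begin{itemize}
\item \emph{Horizontal edges} form a copy of $\Theta_0$ on each level.
\item \emph{Vertical edges} join $(v,h)$ to $(v,h+1)$.
\item \emph{Chords} are added as follows. Let $e$ be an edge of
$\Theta_0$ outside $\mathcal T$, and let $v_0,\dots,v_k$ be the path in
$\mathcal T$ between its ends. Reserve $k$ consecutive levels
$h+1,\dots,h+k$ for $e$. For $1\leq i\leq k$ add a free $G$-orbit of
edges, one of which joins $(v_0,h+i)$ to $(v_i,h+i)$. We call this one
the $i$-th chord of $e$.
\end{itemize}
There are $|G|+1$ edges outside $\mathcal T$, and each needs at most
$|G|-1$ levels. So we can reserve disjoint sets of levels for different
edges. Then every vertex lies on at most two chords and has degree at
most $8$. The group $G$ acts freely on the vertices and on the edges.

\begin{lemma}
\label{build}
The graph $\Theta$ can be built from a single vertex by steps of two
types:

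a) adding a new vertex, joined by one edge to an old vertex;

b) adding an edge which completes a cycle of length at most $5$.
\end{lemma}
\begin{proof}
The first-level copy of $\mathcal T$ and the vertical edges form a
spanning tree, which we build by steps of type a). Once a horizontal
edge is present, cycles of length $4$ give its copies on all levels. In
particular we obtain $\mathcal T$ on every level.

Let $e$ be an edge outside $\mathcal T$. Its first chord is parallel to
a copy of an edge of $\mathcal T$, so it completes a cycle of length
$2$. Once the $i$-th chord is present, the next one completes the cycle
$$
(v_0,h+i),\ (v_i,h+i),\ (v_i,h+i+1),\ (v_{i+1},h+i+1),\ (v_0,h+i+1).
$$
The last chord is parallel to a copy of $e$, so we can add this copy,
and then all copies of $e$. In this way we obtain all horizontal edges.
The remaining chords are now added, in order, using the $G$-translates
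of the same cycles of lengths $2$ and $5$.
\end{proof}

Call a subgraph of $\Theta$ \emph{small} if it is connected and has at
most $5$ vertices. Each vertex lies in a bounded number of small
subgraphs. Let $N$ be $40$ times the number of $G$-orbits of small
subgraphs. Then $N/|G|^2$ is bounded.

Choose integers $m_v\geq N$, constant on the $G$-orbits of vertices. For
each vertex $v$ take an oriented surface $S_v$ of genus $m_v$, with one
boundary circle for each edge at $v$. For each edge join the two
corresponding circles by a band, respecting the orientations. We make
these choices for one vertex and one edge in each orbit, and translate
them by $G$. For a connected subgraph $K$, let $S_K$ be the union of the
surfaces and bands which correspond to its vertices and edges. Disjoint
subgraphs give disjoint subsurfaces. If $K$ is small, then $S_K$ has
genus at least $N$ and at most $40$ boundary components.

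The surface $S_\Theta$ has one boundary circle for each edge. Filling
these circles with disks gives a closed surface $S$, on which $G$ acts
freely and preserves the orientation. Its genus is
$$
g=1+\#\{\mbox{edges}\}-\#\{\mbox{vertices}\}+\sum_v m_v .
$$
This is congruent to $1$ modulo $|G|$. If all $m_v$ are equal to $N$,
then $g/|G|^5$ is bounded, so $g\leq|G|^6$ for large $n$. Increasing
$m_v$ by one on a single orbit increases $g$ by $|G|$. Hence every genus
in Theorem~\ref{modlocal} occurs. Since $g\geq 2$, the action embeds $G$
in $\Mod(S)=\Mod_g$ (see~\cite[Theorem 6.8]{FM}).

\begin{lemma}
\label{smallgen}
The groups $\Mod(S_K)$, with $K$ small, generate $\Mod(S)$.
\end{lemma}
\begin{proof}
Let $M$ be the subgroup which they generate. We follow the steps of
Lemma~\ref{build} and show that $M$ contains $\Mod(S_{\Theta'})$ for
each graph $\Theta'$ obtained on the way. This is clear for a single
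vertex.

A step replaces $\Theta'$ by $\Theta'\cup K$, where $K$ is an edge or a
short cycle, and $K'=K\cap\Theta'$ is a vertex or a path. Up to isotopy,
$S_K$ is obtained from $S_{K'}$ by attaching bands one at a time. This
is clear for a step of type b). For type a) it holds because the surface
at the new vertex is a disk with bands attached. The same bands turn
$S_{\Theta'}$ into $S_{\Theta'\cup K}$.

When a band is attached, the part of $S_K$ already built is connected
and has positive genus. So this part, together with the band, contains a
non-separating curve $c$ which runs once along the band. The curve $c$
is non-separating in every larger surface, and $T_c\in M$ because
$c\subset S_K$. Lemma~\ref{band} now applies to each band in turn.

At the end we find that $M$ contains $\Mod(S_\Theta)$, which maps onto
$\Mod(S)$.
\end{proof}

\subsection{The local elements}

We attach to each vertex $v$ a non-empty set $\tau_v\subset\Omega$, with
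$\tau_{\sigma v}=\sigma\tau_v$, such that the following holds:
\begin{equation}
\label{colour}
\begin{array}{c}
\mbox{if $\sigma\neq 1$, and $v$ and $\sigma v$ lie in a common small
subgraph,}\\
\mbox{then $\sigma$ moves some point of $\tau_v$.}
\end{array}
\end{equation}
For a given $v$ the number of such $\sigma$ is bounded. So we can choose
sets $\tau_v$ of bounded size for one vertex in each orbit, and then
translate them. For a small subgraph $K$ put
$$
\tau_K=\bigcup_{v\in K}\tau_v,\qquad H_K=G_{\tau_K}.
$$
Let $r$ be a bound for the sizes of the sets $\tau_K$. By
(\ref{colour}), the subgraphs $hK$ with $h\in H_K$ are pairwise
disjoint. Since each $\tau_v$ is non-empty, we also have
\begin{equation}
\label{disjoint}
\tau_K\cap\tau_{K'}=\emptyset\quad\Longrightarrow\quad
K\cap K'=\emptyset .
\end{equation}

Let $K$ be small, and let $H\leq G$ be any subgroup for which the
subgraphs $hK$, $h\in H$, are pairwise disjoint. For $f\in\Mod(S_K)$
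define
$$
\Delta_H(f)=\prod_{h\in H}hfh^{-1}\in\Mod(S).
$$
The factors have disjoint supports. Hence $\Delta_H$ is a homomorphism,
and its image commutes with $H$.

\begin{lemma}
\label{pack}
There is a bounded number of elements of $\Mod(S)$, local on a set
$\tau$ of size $r$, such that the group $Q$ generated by them and by $G$
contains $\Delta_{H_K}(\Mod(S_K))$ for every small subgraph $K$.
\end{lemma}
\begin{proof}
Fix $\tau\subset\Omega$ of size $r$. In each orbit of small subgraphs
choose a representative $K$ with $\tau_K\subset\tau$. By
Lemma~\ref{oneboundary}, $\Mod(S_K)$ is generated by the mapping class
groups of $40$ subsurfaces, not necessarily distinct, each with one
boundary component and of genus at least $N$. List all these subsurfaces
as $Y_1,\dots,Y_N$, and let $K_j$ be the representative from which $Y_j$
comes.

Say that distinct indices $i$ and $j$ \emph{conflict} if some translate
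of $K_i$ meets $K_j$. Only a bounded number of small subgraphs meet
$K_j$, and each orbit accounts for $40$ indices. So each index conflicts
with a bounded number of others, and we can divide the indices into a
bounded number of classes without conflicts. For each class
$\mathcal C$, the map
$$
\prod_{j\in\mathcal C}\Mod(Y_j)\longrightarrow\Mod(S),\qquad
(f_j)\longmapsto\prod_{j\in\mathcal C}\Delta_{H_{K_j}}(f_j)
$$
is a homomorphism, because different factors have disjoint supports. By
Lemma~\ref{product} its image is generated by $5$ elements. We take
these $5$ elements for every class.

Condition (L1) holds because $G_\tau\leq H_{K_j}$ for all $j$. Each of
our elements is supported on a union of surfaces $S_K$ with $K=hK_j$ and
$h\in H_{K_j}$. For such $K$ we have $\tau_K=\tau_{K_j}\subset\tau$. Its
conjugate by $\sigma$ is supported on surfaces $S_{K'}$ with
$\tau_{K'}\subset\sigma\tau$. So (L2) follows from (\ref{disjoint}).

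By construction $Q$ contains $\Delta_{H_K}(\Mod(S_K))$ for each
representative $K$. Conjugating by $G$ gives the same for all small $K$.
\end{proof}

\subsection{Separating the translates}

It remains to pass from the simultaneous action on many translates of
$S_K$ to the action on $S_K$ alone.

\begin{lemma}
\label{separate}
The group $Q$ contains $\Mod(S_K)$ for every small subgraph $K$.
\end{lemma}
\begin{proof}
The translates of a vertex $v$ are distinct, so $\Delta_H$ is defined on
$\Mod(S_v)$ for every $H\leq G$. Let $\mathcal H_v$ be the family of
subgroups $H$ with $\Delta_H(\Mod(S_v))\subset Q$. By Lemma~\ref{pack}
it contains $H_K$ for every small $K$ containing $v$. For
$f,f'\in\Mod(S_v)$ we have
$$
[\Delta_H(f),\Delta_{H'}(f')]=\Delta_{H\cap H'}([f,f']).
$$
The group $\Mod(S_v)$ is perfect by Lemma~\ref{perfect}, so
$\mathcal H_v$ is closed under intersections. Let $P_v$ be its smallest
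member.

Let $K$ be a small subgraph containing $v$. Then $P_v\leq H_K$.
Therefore $\Delta_{P_v}$ is defined on $\Mod(S_K)$, and for
$k,f\in\Mod(S_K)$ we have
$$
\Delta_{H_K}(k)\,\Delta_{P_v}(f)\,\Delta_{H_K}(k)^{-1}
=\Delta_{P_v}(kfk^{-1}).
$$
So the elements $f$ with $\Delta_{P_v}(f)\in Q$ form a normal subgroup
of $\Mod(S_K)$. This subgroup contains a twist about a non-separating
curve of $S_v$, hence it is the whole group:
\begin{equation}
\label{spread}
\Delta_{P_v}(\Mod(S_K))\subset Q .
\end{equation}

Apply (\ref{spread}) to an edge $K$ joining $v$ to $w$. It shows that
$P_v\in\mathcal H_w$, so $P_w\leq P_v$. By symmetry $P_w=P_v$. Since
$\Theta$ is connected, all the groups $P_v$ are equal to one group $P$.
Since $G\leq Q$, we have $P_{\sigma v}=\sigma P_v\sigma^{-1}$, and
therefore $P$ is normal in $G$. But $P$ fixes the points of the
non-empty set $\tau_v$, and $G$ is transitive on $\Omega$. Thus $P$ is
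trivial, and (\ref{spread}) is the statement of the lemma.
\end{proof}

Lemmas~\ref{smallgen} and~\ref{separate} give $Q=\Mod(S)$, which proves
Theorem~\ref{modlocal}. Together with Theorem~\ref{local}, this proves
part a) of Theorem~\ref{main} for $n\geq n_0$. For the finitely many
smaller $n$ it is enough to enlarge $C$, since the groups in question
are generated by $4$ involutions~\cite{Ka}. This completes the proof of
Theorem~\ref{main}.

\begin{proof}[Proof of Corollary~\ref{acyl}]
Minasyan and Osin~\cite[Theorem 1.1]{MO} proved that every countable
family of countable acylindrically hyperbolic groups has a common
quotient which is finitely generated and acylindrically hyperbolic. The
groups $\Mod_g$ with $g\geq 3$ are acylindrically hyperbolic
(see~\cite{Os}). Apply the theorem to these groups together with one
infinite hyperbolic group with property (T), and let $\Lambda$ be the
common quotient. Then $\Lambda$ has property (T). It contains a
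non-abelian free group, as every acylindrically hyperbolic group does,
so it has exponential growth. Finally
$\ent(\Lambda)\leq\inf_g\ent(\Mod_g)=0$ by Theorem~\ref{main}.
\end{proof}

\begin{remark}
The congruence condition in Theorem~\ref{modlocal} cannot simply be
dropped. By Kulkarni~\cite{Ku}, a large symmetric group acts faithfully
on a surface of genus $g$ only if $g-1$ is divisible by high powers of
the small primes. We do not know whether $\ent(\Mod_g)$ is bounded away
from zero when, for example, $g-1$ is prime. It would also be
interesting to know whether the group in Corollary~\ref{acyl} can be
chosen finitely presented, and whether non-elementary hyperbolic groups
can have arbitrarily small entropy.
\end{remark}

\end{document}
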